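\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm,a4paper]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Lm}[2]{{L_t^{#1}L_x^{#2}}}
\newcommand{\Ls}[1]{{L_{t,x}^{#1}}}
\newcommand{\lap}{\lessapprox}
\newcommand{\lsm}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\bj}{\mathbf j}
\newcommand{\er}{\mathfrak e}
\newcommand{\NN}{\mathcal N}
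\newcommand{\II}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[3D cubic NLS with non-radial random data]{Almost sure scattering of the 3D cubic nonlinear Schr\"odinger equation without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on $\R^3$ with Wiener randomized data $f^\om$. For every $f\in H^{1/3}(\R^3)$, of any size and with no symmetry, we prove that almost surely the solution is global and its Duhamel term scatters in $H^1$. The best earlier large data result required $f$ to be radial and in $H^s$ with $s>\frac{17}{40}$. The exponent $\frac13$ is optimal for this conclusion: for every $s<\frac13$ there is $f\in H^s$ for which, almost surely, the Duhamel term is not bounded in $H^1$ on any interval $[0,T]$.

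The main new tool is a Morawetz estimate whose weight solves a Monge--Amp\`ere equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:nls}
i\partial_tu+\De u=|u|^2u,\qquad u(0)=u_0,
\end{equation}
for $u:\R\times\R^3\to\mathbb C$. Its flow preserves the mass and the energy,
\[
M(u)=\int_{\R^3}|u|^2\dd x,\qquad \mathcal E(u)=\int_{\R^3}\frac12|\nabla u|^2+\frac14|u|^4\dd x .
\]
The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ maps solutions to solutions and preserves the $\dot H^{1/2}$ norm of the data. The critical regularity is therefore $s=\frac12$.

We begin with the deterministic theory. The equation is locally well-posed in $H^s$ for $s\ge\frac12$, see \cite{Caz}, and ill-posed for $s<\frac12$ \cite{CCT}. Scattering in the energy space is due to Ginibre and Velo \cite{GV}. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} introduced the interaction Morawetz estimate and reached $s>\frac45$. The whole range $s>\frac12$ was obtained by Dodson \cite{Dod} for radial data, and recently by Su and Zhao \cite{SZ} for all data. At $s=\frac12$, Kenig and Merle \cite{KM} proved scattering under an a priori bound.

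Below the critical regularity one may still solve the equation for random data, following Bourgain \cite{Bou94} and Burq and Tzvetkov \cite{BT}. On $\R^3$ the standard randomization is the following.

\begin{defn}[Wiener randomization]
Fix an even $\psi\in C_c^\infty(\R^3)$, supported in $[-1,1]^3$, with $0\le\psi\le1$ and $\sum_{k\in\Z^3}\psi(\xi-k)=1$. Let $\square_k$ be the Fourier multiplier with symbol $\psi(\xi-k)$, and let $(g_k)_{k\in\Z^3}$ be independent standard complex Gaussian variables. The randomization of $f$ is
\[
f^\om=\sum_{k\in\Z^3}g_k(\om)\square_kf .
\]
\end{defn}

For $u_0=f^\om$ with $f\in H^s$, B\'enyi, Oh and Pocovnicu \cite{BOP} proved local well-posedness and small data scattering when $s>\frac14$. Shen, Soffer and Wu \cite{SSW} showed that, for a short time, the Duhamel term $u-e^{it\De}f^\om$ lies in $H^{1/2}$ if $s\ge\frac16$ and in $H^1$ if $s>\frac13$. By means of higher order expansions, Casteras, F\"oldes and Uraltsev \cite{CFU} extended the local and the small data theory to all $s>0$.

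Less is known for large data. For the energy-critical equation on $\R^4$, almost sure scattering with radial $f$ was proved by Killip, Murphy and Visan \cite{KMV} and by Dodson, L\"uhrmann and Mendelson \cite{DLM}. The symmetry can be dropped there if the randomization is changed, see for instance \cite{SSW2}. For \eqref{eq:nls}, almost sure scattering was proved by Camps \cite{Cam} for $s>\frac37$, and by Shen, Soffer and Wu \cite{SSW} for $s>\frac{17}{40}$ with the Duhamel term in $H^1$. Both theorems assume that $f$ is radial, and use this to gain half a derivative for the linear flow in $L^2_tL^\infty_x$. To our knowledge, no large data result with $s<\frac12$ is available for general $f$. The authors of \cite{SSW} ask whether their bound can be lowered to $\frac13$, or even to $\frac16$.

\subsection{Almost sure scattering}
Our main theorem removes the radial assumption and reaches $s=\frac13$. Solutions are understood in the sense of Duhamel's formula.

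\begin{thm}[Global well-posedness and scattering]\label{thm:main}
Let $s\ge\frac13$ and $f\in H^s(\R^3)$. For almost every $\om$, equation \eqref{eq:nls} with $u_0=f^\om$ has a unique solution $u$ such that
\[
u-e^{it\De}f^\om\in C(\R;H^1(\R^3)).
\]
Moreover, $u\in L^5(\R\times\R^3)$, and there are $u_\pm\in H^1(\R^3)$ with
\[
\lim_{t\to\pm\infty}\n{u(t)-e^{it\De}f^\om-e^{it\De}u_\pm}_{H^1}=0 .
\]
\end{thm}

The range of $s$ cannot be enlarged, even locally in time.

\begin{thm}[Optimality]\label{thm:sharp}
For every $s<\frac13$ there is $f\in H^s\cap L^2(\R^3)$ with the following property. Almost surely, there is no $T>0$ for which \eqref{eq:nls} with $u_0=f^\om$ has a solution with $u-e^{it\De}f^\om\in L^\infty([0,T];H^1)$.
\end{thm}

\begin{remark}
\begin{enumerate}
\item Thus the conclusion of the scattering theorem of \cite{SSW} holds for all $f\in H^s$ if and only if $s\ge\frac13$. The endpoint is not covered by the local $H^1$ theory of \cite{SSW}.
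\item The function in Theorem \ref{thm:sharp} is a lacunary sum of the Knapp examples that are used in \cite{SSW,CFU} to test the first Picard iterate.
\item Theorem \ref{thm:sharp} is about the $H^1$ regularity of the Duhamel term. It does not exclude almost sure scattering in a weaker topology for $0<s<\frac13$. We do not settle that question.
\end{enumerate}
\end{remark}

\subsection{A transport Morawetz estimate}
The proof relies on a new a priori bound. For the unperturbed equation it reads as follows.

\begin{thm}\label{thm:mor}
Every solution $u\in C(\R;H^1)$ of \eqref{eq:nls} satisfies
\[
\int_\R\int_{\R^3}|u|^{14/3}\dd x\dd t\lsm M(u_0)^{5/6}\mathcal E(u_0)^{1/2}.
\]
\end{thm}

The interaction Morawetz estimate bounds $\iint|u|^4$ by $M^{3/2}\mathcal E^{1/2}$, so Theorem \ref{thm:mor} has more integrability and a lower power of the mass. Its model is Serre's estimate \cite{Ser} for $\iint\rho^{1/3}p$ in gas dynamics, with $\rho=|u|^2$ and $p=|u|^4$. Serre's theorem needs a nonnegative stress tensor, and the stress tensor of NLS contains the quantum pressure $-\rho D^2\log\rho$, which has no sign. We take as Morawetz weight the convex potential that transports $\rho(t)$ to a uniform density, and observe that for this weight the quantum pressure contributes a nonnegative integral. The computation differentiates the Monge--Amp\`ere equation twice, as in the work of Caffarelli \cite{Caf} and Kolesnikov \cite{Kol} on the regularity of optimal transport.

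\subsection{Sketch of the proof of Theorem \ref{thm:main}}\

\smallskip
$\bullet$ \textbf{High-low decomposition.}
As in \cite{CO,SSW}, we write $u=v+w$, where $v=\sum_{N>N_0}z_N$ is the linear evolution of the frequencies above $N_0$. The goal is to keep the energy of $w$ below $E=N_0^{4/3}$. The main term in the energy increment is
\begin{equation}\label{eq:intro}
\iint|w|^2w\,\De\bar z_N\dd x\dd t .
\end{equation}
Without symmetry, $z_N$ may be a single wave packet, and it gains no derivative in any $\Lm qr$ norm. Moreover, for $N_0<N<E$ the energy bound does not make $w$ perturbative at frequency $N$, whereas the long-time estimates of \cite{Dod,SZ} concern frequencies far above the energy.

\smallskip
$\bullet$ \textbf{A bilinear estimate for $z_N$ and $w$.}
An interaction Morawetz identity for $w$ and a free wave shows that $z_Nw_{\ll N}$ gains half a derivative in $\Ls2$, as if $w$ were a free wave of bounded mass.

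\smallskip
$\bullet$ \textbf{Global space-time bounds.}
We prove Theorem \ref{thm:mor} for the perturbed equation. It splits time into about $E^{5/6}$ intervals on which $w$ is perturbative, where the $\Ls4$ bound would give $E^{3/2}$. This handles $N>E^{4/3}$. The same monotonicity formula also bounds $\iint N^{2/3}|w_{\sim N}|^{2/3}|w_{\ll N}|^{10/3}$.

\smallskip
$\bullet$ \textbf{Energy bound.}
For $N\le E^{4/3}$ we split \eqref{eq:intro} according to the number of high frequency factors of $w$. Each part is estimated by H\"older's inequality and the bounds above. The total increment is $O(E^{467/468+\ep})$.

\subsection{Organization of the paper}
Section \ref{sec:pre} fixes notation and collects deterministic tools. Section \ref{sec:random} contains the almost sure estimates for the linear flow. The transport Morawetz estimate is proved in Section \ref{sec:mor}, Theorem \ref{thm:main} in Section \ref{sec:gwp}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

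\section{Preliminary}\label{sec:pre}

\subsection{Notation}
We write $F(u)=|u|^2u$. The letters $K,L,N$ denote dyadic numbers $1,2,4,\dots$. The multiplier $P_{\le N}$ has symbol $\chi(\xi/N)$, where $\chi$ is smooth, real, radial, equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. Put $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $P_{>N}=1-P_{\le N}$. We abbreviate $w_N=P_Nw$, and likewise $w_{\le N}$ and $w_{>N}$. We also set
\[
w_{\ll N}=w_{\le N/64},\qquad w_{\sim N}=w_{\le2N}-w_{\le N/8},\qquad w^*=\sum_K|w_K| .
\]
Finally, $\kappa_N(x)=cN^3\jb{Nx}^{-4}$, where $c$ is chosen so that $\int\kappa_N=1$.

\subsection{Atom space and bounded variation space}
A pair $(q,r)$ is admissible if $q\ge2$ and $\frac2q+\frac3r=\frac32$. We use the Strichartz estimates \cite{KT} freely. For the spaces $U^p_\De$ and $V^2_\De$ on an interval $I=[a,b)$, and for the next lemma, we refer to \cite{HHK,KTV}.

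\begin{lem}\label{lem:UV}
\begin{enumerate}
\item For $p>2$ we have $U^2_\De\subset V^2_\De\subset U^p_\De\subset\Lm\infty2$. If $(q,r)$ is admissible and $q<\infty$, then $U^q_\De\subset\Lm qr$.
\item If $(i\partial_t+\De)w=G\in\Lm12$, then
\[
\n w_{U^2_\De}\lsm\n{w(a)}_{L^2}+\sup_{\n g_{V^2_\De}\le1}\Big|\int_I\!\int G\bar g\Big| .
\]
\item Fix a function $h(t,x)$. A bound $\n{hg_N}_{\Ls2}\le C_2\n{g(a)}_{L^2}$ for free solutions $g$ implies $\n{hg_N}_{\Ls2}\lsm C_2\n g_{U^2_\De}$. If in addition $\n{hg_N}_{\Ls2}\le C_4\n g_{U^4_\De}$, then
\[
\n{hg_N}_{\Ls2}\lsm C_2\log(2+C_4/C_2)\n g_{V^2_\De}.
\]
\end{enumerate}
\end{lem}

Define
\[
\n w_{X(I)}^2=\sum_KK^2\n{w_K}^2_{U^2_\De(I)},\qquad
\n G_{\NN(I)}^2=\sum_K\sup_{\n g_{V^2_\De(I)}\le1}\Big|\int_I\!\int G\,\overline{g_K}\Big|^2 .
\]
Lemma \ref{lem:UV} and Littlewood--Paley theory give, on $I$,
\begin{align}
\n w_X&\lsm\n{w(a)}_{H^1}+\n G_\NN+\n{\nabla G}_\NN\quad\text{if }(i\partial_t+\De)w=G,\label{eq:X1}\\
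\n G_\NN&\lsm\min\big(\n G_{\Lm12},\n G_{\Ls{10/7}}\big),\qquad
\Big|\int_I\!\int G\cdot\nabla\bar w\Big|\lsm\n G_\NN\n w_X,\label{eq:X2}\\
\n{\jb\nabla w}_{\Ls{10/3}}&+\n w_{\Ls{10}}\lsm\n w_X,\qquad
\n{w_K}_{\Lm qr}\lsm K^{\frac12-\frac2q-\frac3r}\n w_X,\label{eq:X3}
\end{align}
the last bound for $q\ge2$ and $\frac2q+\frac3r\le\frac32$.

We also need Bourgain's bilinear estimate \cite{Bou98,KTV}. If $K\le N$, $\hat\phi$ is supported in $|\xi|\le2K$ and $\hat\phi'$ in $N/4\le|\xi|\le4N$, then
\begin{equation}\label{eq:bil}
\n{e^{it\De}\phi\;e^{it\De}\phi'}_{\Ls2}\lsm KN^{-1/2}\n\phi_{L^2}\n{\phi'}_{L^2}.
\end{equation}
For all $K,N$ we have $\n{g_Nw_K}_{\Ls2}\lsm(NK)^{1/4}\n g_{U^4_\De}\n{w_K}_{U^2_\De}$, by $\Ls4$ bounds. Use this alone when $K\ge N$, and together with \eqref{eq:bil} and Lemma \ref{lem:UV}(3) when $K<N$. Summing in $K$, we get
\begin{equation}\label{eq:bilX}
\n{g_Nw^*}_{\Ls2(I)}\lsm N^{-1/2}(\log2N)^2\n g_{V^2_\De(I)}\n w_{X(I)}.
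\end{equation}

\subsection{Useful lemmas}
For a function $\phi$ on $\R^3$, put
\[
\rho[\phi]=|\phi|^2,\qquad\bj[\phi]=2\im(\bar\phi\nabla\phi),\qquad\sigma[\phi]=4\re(\nabla\bar\phi\otimes\nabla\phi).
\]
A solution of
\begin{equation}\label{eq:forced}
i\partial_tw+\De w=F(w)+\er
\end{equation}
is called \emph{regular} if $w\in C^1([0,T];H^m)$ for all $m$. Its densities satisfy
\begin{equation}\label{eq:laws}
\partial_t\rho+\nabla\cdot\bj=\Gamma,\qquad
\partial_t\bj+\nabla\cdot\big(\sigma-D^2\rho+|w|^4\,\mathrm{Id}\big)=G,
\end{equation}
where $\Gamma=2\im(\bar w\er)$ and $G=4\re(\bar\er\nabla w)-2\nabla\re(\bar w\er)$. For a free solution the same identities hold without $|w|^4$, $\Gamma$ and $G$.

The first lemma is the perturbed form of the estimate of \cite{CKSTT}.

\begin{lem}[{\cite[Lemma 5.2]{SSW}}]\label{lem:L4}
If $v$ is a free solution and $w$ is a regular solution of \eqref{eq:forced} with $\er=F(v+w)-F(w)$, then
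\[
\n w_{\Ls4}^4\lsm\n w^2_{\Lm\infty2}\n w^2_{L^\infty_t\dot H^{1/2}_x}+\n{\nabla w}^2_{\Lm\infty2}\n w^4_{\Lm\infty2}\n v^2_{\Lm2\infty}+\n v^4_{\Ls4}.
\]
\end{lem}

The second is an interaction estimate for two different solutions, in the spirit of Planchon and Vega \cite{PV}. Put
\[
Y[w,z](x,y)=z(y)\nabla w(x)-w(x)\nabla z(y).
\]

\begin{lem}\label{lem:pair}
Let $w$ be a regular solution of \eqref{eq:forced}, and let $z=e^{it\De}\phi$ with $\hat\phi$ supported in $|\xi|\lsm N$. Then
\[
\int_0^T\!\!\iint\frac{|Y[w,z]|^2}{\jb{x-y}^3}\dd x\dd y\dd t\lsm\big(\n w_{\Lm\infty2}+\n\er_{\Lm12}\big)\big(\n{\nabla w}_{\Lm\infty2}+N\n w_{\Lm\infty2}\big)\n\phi^2_{L^2}.
\]
\end{lem}

\begin{proof}
Let $a(x)=\jb x$. Then $|\nabla a|\le1$, $D^2a\ge\jb x^{-3}\mathrm{Id}$, $0\le\De a\le3$ and $\De^2a\le0$. Consider
\[
\mathcal M(t)=\iint\nabla a(x-y)\cdot\big(\bj[w](x)\rho[z](y)-\rho[w](x)\bj[z](y)\big)\dd x\dd y .
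\]
By \eqref{eq:laws} and integration by parts, with $Y=Y[w,z]$,
\begin{align*}
\mathcal M'={}&\iint4D^2a\,Y\cdot\bar Y-4\De^2a\,|w(x)z(y)|^2+\De a\,|w(x)|^4|z(y)|^2\\
&+\iint\nabla a\cdot\big(G(x)\rho[z](y)-\Gamma(x)\bj[z](y)\big).
\end{align*}
The three terms on the first line are nonnegative. In the second line, move the gradient in $G$ onto $\nabla a$. This line is then $O\big(\n\er_{L^2}(\n{\nabla w}_{L^2}+N\n w_{L^2})\n\phi_{L^2}^2\big)$. The same bound with $\n w_{L^2}$ in place of $\n\er_{L^2}$ holds for $\mathcal M$. Now integrate in time.
\end{proof}

The quantity $Y$ controls products of pieces with separated frequencies.

\begin{lem}\label{lem:extract}
For $l=1,2$ let $m_l(\xi)=b_l((\xi-\xi_l)/R_l)$, where $R_l\lsm N$ and $b_l$ lies in a fixed bounded subset of $C_c^\infty$. Assume $|\xi-\eta|\sim N$ on the support of $m_1(\xi)m_2(\eta)$. Then
\[
|m_1(D)w(x)\,m_2(D)z(x)|^2\lsm N^{-2}\iint\kappa_{R_1}(x-y)\kappa_{R_2}(x-y')\,|Y[w,z](y,y')|^2\dd y\dd y' .
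\]
\end{lem}

\begin{proof}
The Fourier transform of $Y[w,z]$ is $i(\xi-\eta)\hat w(\xi)\hat z(\eta)$. So the product equals $(\mathcal K*Y)(x,x)$, where $\mathcal K$ has symbol $-im_1(\xi)m_2(\eta)(\xi-\eta)/|\xi-\eta|^2$. Integration by parts gives $|\mathcal K(y,y')|\lsm N^{-1}\kappa_{R_1}(y)\kappa_{R_2}(y')$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Almost sure Strichartz estimates}\label{sec:random}

Let $f\in H^{1/3}$. Put $\Lambda_1=\{k\in\Z^3:|k|\le1\}$ and $\Lambda_N=\{k\in\Z^3:N/2<|k|\le N\}$ for $N\ge2$, and define
\[
z_N=\sum_{k\in\Lambda_N}g_ke^{it\De}\square_kf,\qquad Z_N=\big|(z_N,N^{-1}\nabla z_N,N^{-2}\De z_N)\big| .
\]
Then $e^{it\De}f^\om=\sum_Nz_N$, and $z_N$ has frequencies in $N/2-2\le|\xi|\le N+2$. For $k\in\Lambda_N$ let $\phi_k=(\square_kf,N^{-1}\nabla\square_kf,N^{-2}\De\square_kf)$, and put
\[
S_N=\Big(\sum_{k\in\Lambda_N}|e^{it\De}\phi_k|^2\Big)^{1/2},\qquad a_N^2=N^{2/3}\sum_{k\in\Lambda_N}\n{\phi_k}_{L^2}^2 .
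\]
Note that $\sum_Na_N^2\lsm\n f^2_{H^{1/3}}$.

\begin{lem}\label{lem:random}
Almost surely
\begin{equation}\label{eq:R1}
\sum_NN^{2/3}\big(\n{Z_N}^2_{\Lm\infty2}+\n{Z_N}^2_{\Lm36}\big)<\infty,
\end{equation}
and for every $\ep>0$ there is $C_\ep=C_\ep(f,\om)$ such that
\begin{align}
\n{Z_N}_{\Lm qr}&\le C_\ep N^{-1/3+\ep}&&\text{if }q\ge2,\ \tfrac2q+\tfrac3r\le\tfrac32,\label{eq:R2}\\
\n{Z_Nh}_{\Ls2}&\le K^\ep\n{S_Nh}_{\Ls2}+C_\ep K^{-2}\n h_{\Lm\infty3}&&\text{for all }K\ge N\text{ and all }h.\label{eq:R3}
\end{align}
\end{lem}

\begin{proof}
Let $q,r<\infty$ be as in \eqref{eq:R2}. The Strichartz estimate and Bernstein's inequality on unit cubes give $\n{S_N}_{\Lm qr}\lsm a_NN^{-1/3}$. Since the $g_k$ are Gaussian, $\n{Z_N(t,x)}_{L^p_\om}\lsm_pS_N(t,x)$. By Minkowski's inequality with $p\ge\max(q,r)$,
\[
\mathbb E\sum_NN^{2/3}\n{Z_N}^2_{\Lm qr}\lsm\sum_Na_N^2<\infty .
\]
The same holds for $\Lm\infty2$ by Plancherel's theorem. This proves \eqref{eq:R1}.

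Bernstein's inequality gives $\n{Z_N}_{\Lm2\infty}\lsm N^{3/r}\n{Z_N}_{\Lm2r}$. Applied in space-time, it gives $\n{Z_N}_{\Ls\infty}\lsm N^{5/r}\n{Z_N}_{\Ls r}$. Taking $r$ to be a large integer, we obtain \eqref{eq:R2} at $(q,r)=(2,\infty)$ and $(\infty,\infty)$. Interpolation with $(2,6)$ and $(\infty,2)$ gives the other cases.

For an integer $p$ let $B_N=Z_N^{p+1}S_N^{-p}$, with $B_N=0$ where $S_N=0$. Then $Z_N\le\lambda S_N+\lambda^{-p}B_N$ for all $\lambda>0$. Also $\n{B_N(t,x)}_{L^6_\om}\lsm_pS_N(t,x)$, so $\sum_N\n{B_N}^2_{\Lm26}<\infty$ almost surely. The choice $\lambda=K^\ep$, $p\ge2/\ep$ yields \eqref{eq:R3}.
\end{proof}

\begin{cor}\label{cor:random}
Let $\om$ be as in Lemma \ref{lem:random}, and let $N\ge2^{10}$.
\begin{enumerate}
\item If $\hat\phi$ is supported in $|\xi|\le N/16$, then $\n{Z_Ne^{it\De}\phi}_{\Ls2}\le C_\ep N^{-5/6+\ep}\n\phi_{L^2}$.
\item If $K\ge16N$, then $\n{Z_Ng_K}_{\Ls2(I)}\le C_\ep N^{-1/3}K^{-1/2+\ep}\n g_{V^2_\De(I)}$.
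\end{enumerate}
\end{cor}

\begin{proof}
For each $k\in\Lambda_N$, a Galilean transformation moves $\phi_k$ to frequencies $|\xi|\le2$. It moves the other factor to frequencies of size $N$ in case (1), and of size $K$ in case (2). Hence \eqref{eq:bil} gives
\[
\n{S_Ne^{it\De}\phi}_{\Ls2}\lsm N^{-5/6}\n\phi_{L^2},\qquad\n{S_Ne^{it\De}P_K\phi}_{\Ls2}\lsm N^{-1/3}K^{-1/2}\n\phi_{L^2}
\]
in the two cases. Now \eqref{eq:R3} and Bernstein's inequality prove (1), and (2) for free $g$. To pass to $V^2_\De$, use Lemma \ref{lem:UV}(3) and $\n{Z_Ng_K}_{\Ls2}\lsm\n{Z_N}_{\Lm2\infty}\n g_{U^4_\De}$.
\end{proof}

\section{The transport Morawetz estimate}\label{sec:mor}

\subsection{A monotonicity formula on the torus}
We work first on $\T_R=(\R/R\Z)^3$, where there are no boundary terms. We use the following known result \cite{Li,CL}. If $h>0$ is smooth on $\T_R$ and has average $1$, then there is a unique smooth $\Phi$ on $\T_R$ of average $0$ such that
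\[
\mathrm{Id}+D^2\Phi>0,\qquad\det(\mathrm{Id}+D^2\Phi)=h .
\]

\begin{lem}\label{lem:torus}
Let $\rho,\bj\in C^1([0,T];C^\infty(\T_R))$ with $\rho>0$. Let $G,\Pi\in C([0,T];C^\infty(\T_R))$, where $\Pi$ is symmetric and nonnegative. Assume
\[
\partial_t\rho+\nabla\cdot\bj=0,\qquad\partial_t\bj+\nabla\cdot\Sigma=G,\qquad\Sigma=\frac{\bj\otimes\bj}\rho-\rho D^2\log\rho+\Pi .
\]
Then, with $m=\int_{\T_R}\rho$ and an absolute implicit constant,
\[
\int_0^T\!\!\int_{\T_R}(\rho\det\Pi)^{1/3}\lsm m^{1/3}\Big(\n\bj_{\Lm\infty1}+\n G_{\Ls1}+\frac1R\int_0^T\!\!\int_{\T_R}\tr\Sigma\Big).
\]
\end{lem}

\begin{proof}
Let $\Phi(t)$ be the solution for $h=R^3\rho(t)/m$. Write $A=\mathrm{Id}+D^2\Phi$, and let $A^{cd}$ be the entries of $A^{-1}$. The cofactor matrix of $A$ is divergence free and equals $R^3m^{-1}\rho A^{-1}$. Therefore
\begin{equation}\label{eq:piola}
\partial_c(\rho A^{cd})=0 .
\end{equation}
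The linearization of the equation is $\nabla\cdot(\cof A\,\nabla\,\cdot\,)$, which is an isomorphism between H\"older spaces of functions of average $0$. By the implicit function theorem, $\Phi\in C^1([0,T];C^\infty)$. Since $\partial_c^2\Phi\ge-1$ for each $c$ and $\Phi$ is periodic, $|\nabla\Phi|\lsm R$.

Put $\mathcal M(t)=\int\nabla\Phi\cdot\bj$. Then
\[
\mathcal M'=I_1+I_2+\int A:\Pi-\int\tr\Sigma+\int\nabla\Phi\cdot G,
\]
where
\[
I_1=\int\nabla\partial_t\Phi\cdot\bj+\rho^{-1}A\bj\cdot\bj,\qquad I_2=-\int\rho A:D^2\log\rho .
\]
We claim that $I_1,I_2\ge0$.

Differentiating the Monge--Amp\`ere equation in $t$ gives $\nabla\cdot(\rho A^{-1}\nabla\partial_t\Phi)=-\nabla\cdot\bj$. Testing with $\partial_t\Phi$, we find $\int\rho A^{-1}\nabla\partial_t\Phi\cdot\nabla\partial_t\Phi=-\int\nabla\partial_t\Phi\cdot\bj$. Hence
\[
I_1=\int\big|\rho^{1/2}A^{-1/2}\nabla\partial_t\Phi+\rho^{-1/2}A^{1/2}\bj\big|^2\ge0 .
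\]

Next let $B_a=A^{-1/2}(\partial_aA)A^{-1/2}$, a symmetric matrix. Differentiate the equation twice in $x$, and use $\partial_a\partial_bA_{cd}=\partial_c\partial_dA_{ab}$. This gives
\[
\partial_a\partial_b\log\rho=A^{cd}\partial_c\partial_dA_{ab}-\tr(B_aB_b).
\]
Integrating by parts with \eqref{eq:piola},
\[
I_2=\int\rho A^{cd}\,\partial_cA_{ab}\,\partial_dA_{ab}+\int\rho A_{ab}\tr(B_aB_b).
\]
Both integrands are nonnegative, because $A$ and the Gram matrix $(\tr B_aB_b)_{a,b}$ are nonnegative. This proves the claim.

Finally, the inequality of arithmetic and geometric means gives
\[
A:\Pi\ge3(\det A\det\Pi)^{1/3}=3Rm^{-1/3}(\rho\det\Pi)^{1/3}.
\]
Integrate in time, use $|\mathcal M|\lsm R\n\bj_{L^1}$, and divide by $R$.
\end{proof}

\subsection{The perturbed equation}
Lemma \ref{lem:torus} allows a source of momentum but no source of mass. We shall cancel the latter by adding free wave packets to $w$.

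\begin{prop}\label{prop:mor}
Let $w$ be a regular solution of \eqref{eq:forced} on $[0,T]$, and let $N\ge64$. Put $D_L=\jb{L/N}^{-2}\n{P_L(\bar w\er)}_{\Ls1}$ and
\[
\mathsf M=\n w^2_{\Lm\infty2}+\sum_LD_L,\qquad
\mathsf P=\n w_{\Lm\infty2}\n{\nabla w}_{\Lm\infty2}+\n{\er\nabla w}_{\Ls1}+\sum_LLD_L .
\]
Then
\[
\int_0^T\!\!\int_{\R^3}|w_{\le N}|^{14/3}+N^{2/3}|w_{\sim N}|^{2/3}|w_{\ll N}|^{10/3}\dd x\dd t\lsm\mathsf M^{1/3}\mathsf P .
\]
\end{prop}

\begin{proof}
We may assume $\mathsf M>0$.

\emph{Step 1: mixtures.} Let $(\phi_\alpha)$ be a family of functions indexed by a measure space. Let $\rho,\bj,\sigma$ be the integrals in $\alpha$ of $\rho[\phi_\alpha],\bj[\phi_\alpha],\sigma[\phi_\alpha]$. Where $\rho>0$, define
\[
\Theta=\sigma-\rho^{-1}(\bj\otimes\bj+\nabla\rho\otimes\nabla\rho),\quad\text{so that}\quad
\sigma-D^2\rho=\frac{\bj\otimes\bj}\rho-\rho D^2\log\rho+\Theta .
\]
Since $\int\bar\phi_\alpha\nabla\phi_\alpha\dd\alpha=\frac12(\nabla\rho+i\bj)$, we have, for $\theta\in\R^3$,
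\[
\Theta\theta\cdot\theta=4\min_{c\in\mathbb C}\int|\theta\cdot\nabla\phi_\alpha-c\phi_\alpha|^2\dd\alpha .
\]
So $\Theta\ge0$, and $\Theta$ increases when the family is enlarged. Lagrange's identity gives
\begin{equation}\label{eq:lagrange}
\rho\tr\Theta=2\iint|\phi_\alpha\nabla\phi_\beta-\phi_\beta\nabla\phi_\alpha|^2\dd\alpha\dd\beta .
\end{equation}

\emph{Step 2: removing the source of mass.} Let $\Gamma$ and $G$ be as in \eqref{eq:laws}, and let $\gamma_L=\pi^{-3/4}L^{3/2}e^{-L^2|x|^2/2}$. Define real functions $s_L(t,x)$, with frequencies $|\xi|\le2L$, by
\[
s_L*\gamma_L^2=P_L(\kappa_N*\Gamma).
\]
The Fourier transform of $\gamma_L^2$ is $e^{-|\xi|^2/4L^2}$, and all derivatives of $\kappa_1$ are integrable. Hence $\n{s_L(t)}_{L^1}\lsm_l\jb{L/N}^{-l}\n{P_L\Gamma(t)}_{L^1}$ for every $l$. In particular $\n{s_L}_{\Ls1}\lsm D_L$.

Write $s_L=s_L^+-s_L^-$ with $s_L^\pm=\max(\pm s_L,0)$. For each of the three densities $q=\rho,\bj,\sigma$ put
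\[
q(t)=\kappa_N*q[w(t)]+\sum_L\int_0^ts_L^-(\tau)*q[e^{i(t-\tau)\De}\gamma_L]\dd\tau+\sum_L\int_t^Ts_L^+(\tau)*q[e^{i(t-\tau)\De}\gamma_L]\dd\tau ,
\]
and put $p=\kappa_N*|w|^4$. These fields belong to $C^1([0,T];W^{l,1}(\R^3))$ for every $l$. At each time, $\rho,\bj,\sigma$ are the densities of a mixture of translates of $w$ and of Gaussian wave packets.

Differentiating the limits of integration produces $-\sum_Ls_L*\gamma_L^2=-\kappa_N*\Gamma$ in the mass equation. It produces nothing in the momentum equation, as $\bj[\gamma_L]=0$. Thus
\begin{equation}\label{eq:laws2}
\partial_t\rho+\nabla\cdot\bj=0,\qquad\partial_t\bj+\nabla\cdot(\sigma-D^2\rho+p\,\mathrm{Id})=\kappa_N*G .
\end{equation}
Since $\n{\gamma_L}_{L^2}=1$ and $\n{\nabla\gamma_L}_{L^2}\sim L$, we have
\[
\n\rho_{\Lm\infty1}\lsm\mathsf M,\qquad\n\bj_{\Lm\infty1}+\n{\kappa_N*G}_{\Ls1}\lsm\mathsf P .
\]

\emph{Step 3: periodization.} Sum all the fields over their translates by $R\Z^3$, and add the constant $\mathsf MR^{-3}$ to $\rho$. This enlarges the mixture by its translates and by a constant function. The new fields are smooth on $\T_R$, have $\rho>0$, and satisfy \eqref{eq:laws2} and the bounds of Step 2. Lemma \ref{lem:torus} applies with $\Pi=\Theta+p\,\mathrm{Id}$. The integral $\iint\tr\Sigma=\iint(\tr\sigma+3p)$ is finite and does not depend on $R$.

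Let $\rho_0=\kappa_N*|w|^2$ and $p_0=\kappa_N*|w|^4$. Let $\Theta_0$ belong to the mixture of the translates $w(\cdot-y)$ with measure $\kappa_N(y)\dd y$. By Step 1,
\[
\rho\det\Pi\ge\rho(p^3+p^2\tr\Theta)\ge\rho_0p_0^3+p_0^2\,\rho_0\tr\Theta_0 .
\]
By Jensen's inequality, $|w_{\le N}|+|w_{\ll N}|\lsm\kappa_N*|w|\le\rho_0^{1/2}\le p_0^{1/4}$. By \eqref{eq:lagrange} and Lemma \ref{lem:extract} with $z=w$, we have $\rho_0\tr\Theta_0\gtrsim N^2|w_{\sim N}w_{\ll N}|^2$. Therefore
\[
\rho\det\Pi\gtrsim|w_{\le N}|^{14}+N^2|w_{\sim N}|^2|w_{\ll N}|^{10}.
\]
Take cube roots, integrate over $[0,T]\times[-\frac R2,\frac R2]^3$, and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mor}]
For regular solutions, apply Proposition \ref{prop:mor} with $\er=0$, use the conservation laws, and let $N,T\to\infty$. Negative times follow by time reversal. The general case follows by approximating $u_0$ in $H^1$ and using Fatou's lemma.
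\end{proof}

\section{Global well-posedness and scattering}\label{sec:gwp}

\subsection{Reduction to the deterministic problem}
It suffices to treat $s=\frac13$. Fix $\om$ as in Lemma \ref{lem:random}. From now on, constants may depend on $f$ and $\om$.

For dyadic $n>N_0\ge2^{20}$, let $u^{(n)}$ solve \eqref{eq:nls} with data $\sum_{N\le n}z_N(0)$. These data have compact Fourier support, so $u^{(n)}$ is global and regular \cite{Caz}. Put
\[
v^{(n)}=\sum_{N_0<N\le n}z_N,\qquad w^{(n)}=u^{(n)}-v^{(n)} .
\]

\begin{prop}\label{prop:main}
There are $N_0$ and $C$ such that $\n{w^{(n)}}_{X([0,T))}\le C$ for all $n>N_0$ and all $T>0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Proposition \ref{prop:main}]
The law of $\overline{f^\om}$ is that of the randomization of $\bar f$, so we may restrict to $t\ge0$. By \eqref{eq:X3} and \eqref{eq:R2}, the functions $u^{(n)}$ are bounded in $L^5([0,\infty)\times\R^3)$.

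For two solutions $u,u'$ we have
\[
\n{F(u)-F(u')}_{\Ls{10/7}}\lsm\big(\n u^2_{\Ls5}+\n{u'}^2_{\Ls5}\big)\n{u-u'}_{\Ls{10/3}}.
\]
Dividing time into intervals on which both $\Ls5$ norms are small, we get from the Strichartz estimates
\begin{equation}\label{eq:lip}
\n{u-u'}_{\Lm\infty2\cap\Ls{10/3}}\le C\big(\n u_{\Ls5},\n{u'}_{\Ls5}\big)\n{u(0)-u'(0)}_{L^2}.
\end{equation}
Hence $u^{(n)}$ converges in $C_tL^2_x\cap\Ls{10/3}$ to a solution $u\in\Ls5$ with data $f^\om$. Every function in $e^{it\De}f^\om+C_tH^1_x$ lies in $\Ls5\cap\Ls{10/3}$ on bounded time intervals, so \eqref{eq:lip} also gives uniqueness.

The functions $w^{(n)}$ converge in $\Lm\infty2$ to $w=u-\sum_{N>N_0}z_N$. The supremum norm and the $2$-variation are lower semicontinuous under this convergence. So Proposition \ref{prop:main} gives $\sum_KK^2\n{w_K}^2_{V^2_\De([0,\infty))}<\infty$. It follows that $\sum_Ke^{-it\De}w_K(t)$ converges in $H^1$ uniformly in $t$. Each term is continuous and, having finite $2$-variation, has a limit as $t\to\infty$. Thus $e^{-it\De}w(t)$ is continuous in $H^1$ and converges in $H^1$. Finally, $u-e^{it\De}f^\om=w-\sum_{N\le N_0}z_N$, and the last sum is a free wave in $H^1$.
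\end{proof}

\subsection{Global space-time estimates}\label{sec:st}
We drop the superscript $(n)$. Then $w$ is a regular solution of \eqref{eq:forced} with $\er=F(v+w)-F(w)$. Put
\[
E=N_0^{4/3},\qquad\text{and let $N_1$ be dyadic with }E^{4/3}\le N_1<2E^{4/3}.
\]
In this subsection and the next, $N_0$ is large and we make the bootstrap assumption
\begin{equation}\label{eq:boot}
\n{\nabla w(t)}^2_{L^2}+\n{w(t)}^4_{L^4}\le E\qquad\text{for }0\le t\le T .
\end{equation}
Norms are taken over $[0,T]\times\R^3$ unless an interval is shown.

We write $A\lap B$ if $A\le C_\ep(E\mathfrak N)^\ep B$ for every $\ep>0$. Here $\mathfrak N$ is the largest free frequency parameter in the inequality, or $1$ if there is none. No constant depends on $N_0$, $n$, $T$ or the time interval.

Besides $w^*=\sum_K|w_K|$ we use the majorants
\[
v^*=\sum_{N_0<K\le n}Z_K,\qquad u^*=v^*+w^* .
\]
On a starred function, the subscripts $\ll N$ and $\gtrsim N$ restrict the sums to $K\le N/64$ and $K>N/64$ respectively. By \eqref{eq:R2}, conservation of the mass of $u$, and \eqref{eq:boot},
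\begin{equation}\label{eq:basic}
\n{v^*}_{\Lm qr}\lap E^{-1/4},\qquad\n w_{\Lm\infty2}\lsm1,\qquad\n{w_L}_{\Lm\infty2}+\n{w_{>L}}_{\Lm\infty2}\lsm\frac{E^{1/2}}L,
\end{equation}
for all $(q,r)$ as in \eqref{eq:R2}.

Let $\tilde u=|w|+v^*$, so that $|\er|\lsm v^*\tilde u^2$. Lemma \ref{lem:L4} and \eqref{eq:basic} give
\begin{equation}\label{eq:L4}
\n{\tilde u}^2_{\Ls4}\lap E^{1/4},\qquad\n\er_{\Lm12}\lsm\n{v^*\tilde u^2}_{\Lm12}\le\n{v^*}_{\Lm2\infty}\n{\tilde u}^2_{\Ls4}\lap1 .
\end{equation}

\begin{lem}[Bilinear estimates]\label{lem:bil}
For $N>N_0$,
\begin{gather}
\n{Z_Nu^*_{\ll N}}_{\Ls2}\lap N^{-5/6},\qquad\n{Z_Nw^*_{\gtrsim N}}_{\Ls2}\lap N^{-4/3}E^{1/2},\label{eq:b1}\\
\n{Z_Nu^*}_{\Ls2}\lap N^{-2/3}.\label{eq:b2}
\end{gather}
\end{lem}

\begin{proof}
Let $K\le N/64$, and let $z$ be a component of $e^{it\De}\phi_k$ with $k\in\Lambda_N$. Apply Lemma \ref{lem:extract} with $R_1=K$ and $R_2=1$, and integrate in $x$, noting that $\kappa_K*\kappa_1\lsm\jb x^{-3}$. By Lemma \ref{lem:pair}, \eqref{eq:basic} and \eqref{eq:L4},
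\[
\n{w_Kz}^2_{\Ls2}\lap N^{-2}(E^{1/2}+N)\n{z(0)}^2_{L^2}\lsm N^{-1}\n{z(0)}^2_{L^2}.
\]
Summing in $k$ gives $\n{S_Nw_K}_{\Ls2}\lap N^{-5/6}$. By \eqref{eq:R3}, the same bound holds for $Z_Nw_K$. It holds for $Z_NZ_K$ by Corollary \ref{cor:random}(1). There are $O(\log N)$ values of $K$, so the first bound follows.

For the high frequencies use $\n{Z_N}_{\Lm2\infty}\lap N^{-1/3}$, together with
\[
\n{w^*_{\gtrsim N}}_{\Lm\infty2}\lsm N^{-1}E^{1/2},\qquad\n{v^*_{\gtrsim N}}_{\Lm\infty2}\lsm N^{-1/3}.
\]
This gives the second bound. Since $E^{1/2}\le N^{2/3}$, it also gives \eqref{eq:b2}.
\end{proof}

\begin{lem}[Transport Morawetz bound]\label{lem:tm}
For $N_0<N\le N_1$,
\[
\iint|w_{\le N}|^{14/3}+N^{2/3}|w_{\sim N}|^{2/3}|w_{\ll N}|^{10/3}\dd x\dd t\lap E^{1/2}.
\]
\end{lem}

\begin{proof}
We estimate the quantities in Proposition \ref{prop:mor}. By \eqref{eq:L4}, $\n{\bar w\er}_{\Ls1}\lap1$ and $\n{\er\nabla w}_{\Ls1}\lap E^{1/2}$. In particular $\mathsf M\lap1$.

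For $L\ge2$, let $v'$ be the part of $v$ made of the $z_K$ with $K\le L$, and let $\er'=F(v'+w)-F(w)$. Pointwise,
\[
|\nabla(\bar w\er')|+L|\bar w(\er-\er')|\lsm|\nabla w|v^*\tilde u^2+\sum_{K>N_0}\min(K,L)Z_K|w|\tilde u^2 .
\]
By Bernstein's inequality, \eqref{eq:L4} and \eqref{eq:b1},
\begin{align*}
L\n{P_L(\bar w\er)}_{\Ls1}&\lsm\n{\nabla(\bar w\er')}_{\Ls1}+L\n{\bar w(\er-\er')}_{\Ls1}\\
&\lap E^{1/2}+E^{1/4}\big(L^{1/6}+N_0^{-1/3}E^{1/2}\big)\lsm E^{1/2}+L^{1/6}E^{1/4}.
\end{align*}
Hence $\mathsf P\lap E^{1/2}+N^{1/6}E^{1/4}\lsm E^{1/2}$, because $N\lsm E^{3/2}$.
\end{proof}

We turn to the terms in which a derivative falls on $v$. For an interval $I\subset[0,T]$ put
\begin{align*}
\alpha_N(I)&=N^{1/2}\n{Z_Nu^*_{\ll N}}_{\Ls2(I)}+NE^{-1/2}\n{Z_Nw^*_{\gtrsim N}}_{\Ls2(I)},\\
\beta_N(I)&=N\n{Z_Nv^*_{\gtrsim N}(u^*_{\ll N}+v^*_{\gtrsim N})}_{\Lm12(I)}.
\end{align*}

\begin{lem}\label{lem:dv}
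Let $N_0<N\le n$. Let $G_N$ be $Q\nabla z_N$ or $Q\nabla\bar z_N$, where $Q$ is a product of two factors taken from $v,\bar v,w,\bar w$. If $\n w_{\Ls5(I)}\le1$, then
\begin{equation}\label{eq:dv}
\n{G_N}_{\NN(I)}\le C_\ep N^\ep\big(E^{1/2}+\n w_{X(I)}\big)\alpha_N(I)+C\beta_N(I).
\end{equation}
Moreover,
\begin{equation}\label{eq:ab}
\alpha_N([0,T])\lap N^{-1/3},\qquad\sum_{N>N_0}\beta_N([0,T])\lsm1 .
\end{equation}
\end{lem}

\begin{proof}
Split $w=w_{\ll N}+w_{>N/64}$. Split $v$ into its terms $z_K$ with $K\le N/64$ and with $K>N/64$. Expanding $Q$ gives three kinds of terms.

Suppose both factors are low. Then the term has frequencies in $N/4<|\xi|<2N$, so it pairs only with $g_K$ for $N/4\le K\le2N$. The pairing is at most $N\n{Z_Nu^*_{\ll N}}_{\Ls2(I)}\n{g_Ku^*_{\ll N}}_{\Ls2(I)}$. By \eqref{eq:bilX} and Corollary \ref{cor:random}(2), the last norm is at most $C_\ep N^{-1/2+\ep}(1+\n w_{X(I)})\n g_{V^2_\De}$.

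Suppose one factor is $w_{>N/64}$ or its conjugate. The other factor is $O(1)$ in $\Ls5(I)$. So the term is $O\big(N\n{Z_Nw^*_{\gtrsim N}}_{\Ls2(I)}\big)$ in $\Ls{10/7}(I)$.

The remaining terms are $O(\beta_N(I))$ in $\Lm12(I)$. In view of \eqref{eq:X2}, this proves \eqref{eq:dv}.

The bound for $\alpha_N$ is \eqref{eq:b1}. For $\beta_N$, we first have
\[
N\n{Z_Nu^*_{\ll N}}_{\Ls2}\n{v^*_{\gtrsim N}}_{\Lm2\infty}\lap N^{-1/6},
\]
and the sum of these over $N>N_0$ is $O(1)$. Next, $c_N=N^{1/3}\n{Z_N}_{\Lm36}$ is square summable by \eqref{eq:R1}. Hence
\[
\sum_NN\n{Z_N(v^*_{\gtrsim N})^2}_{\Lm12}\le\sum_Nc_N\Big(\sum_{K>N/64}(N/K)^{1/3}c_K\Big)^2\lsm1 .\qedhere
\]
\end{proof}

\begin{lem}[Partition of time]\label{lem:partition}
There is a partition $\II$ of $[0,T)$ into intervals such that
\[
\#\II\lap E^{5/6},\qquad\n w_{\Ls5(I)}\le1,\qquad\n w_{X(I)}\lsm E^{1/2}\quad(I\in\II).
\]
Moreover, $\n w^{14/3}_{\Ls{14/3}}\lap E^{1/2}$.
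\end{lem}

\begin{proof}
Let $\delta$ be a small constant. Choose consecutive intervals with $\n w_{\Ls5(I)}=\delta$, except that the norm may be smaller on the last one. For large $N_0$ we have $\n u_{\Ls5(I)}\le2\delta$.

The gradient $\nabla F(u)$ is the sum of a term $O(|u|^2|\nabla w|)$ and of terms $G_N$. We estimate $F(u)$ and the first term in $\Ls{10/7}$. By \eqref{eq:X1}--\eqref{eq:X3} and Lemma \ref{lem:dv},
\[
\n w_{X(I)}\lsm E^{1/2}+\delta^2\n w_{X(I)}+C_\ep E^{-1/4+\ep}\big(E^{1/2}+\n w_{X(I)}\big).
\]
The left side is finite, since $w$ is regular. So $\n w_{X(I)}\lsm E^{1/2}$ if $\delta$ is small and $N_0$ is large.

By \eqref{eq:X3}, $\n{w_{>N_1}}_{\Ls5(I)}\lsm N_1^{-1/2}E^{1/2}\le E^{-1/6}$. On every interval but the last we therefore have
\[
\frac\delta2\le\n{w_{\le N_1}}_{\Ls5(I)}\le\n{w_{\le N_1}}^{7/8}_{\Ls{14/3}(I)}\n{w_{\le N_1}}^{1/8}_{\Ls{10}(I)}\lsm\n{w_{\le N_1}}^{7/8}_{\Ls{14/3}(I)}E^{1/16}.
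\]
That is, $\n{w_{\le N_1}}^{14/3}_{\Ls{14/3}(I)}\gtrsim E^{-1/3}$. Lemma \ref{lem:tm} now gives $\#\II\lap E^{5/6}$.

Finally, \eqref{eq:X3} gives $\n{w_{>N_1}}^{14/3}_{\Ls{14/3}(I)}\lsm N_1^{-8/3}E^{7/3}\le E^{-1/3}$. Summing over $I$ and using Lemma \ref{lem:tm} once more proves the last claim.
\end{proof}

The last lemma of this subsection gives three bounds for the high frequencies of $w$. The third is an inhomogeneous Strichartz estimate with non-admissible exponents, of the kind studied in \cite{Fos}. We need it only at the endpoint $s=\frac13$.

\begin{lem}\label{lem:high}
Let $2^{-10}N_0\le L\le E^{3/2}$.
\begin{enumerate}
\item $\n{w_L}^{10/3}_{\Ls{10/3}}\lap L^{-13/3}E^{7/2}$.
\item $\n{w_{>L}}_{\Lm26}\lap L^{-1/2}E^{11/24}$.
\item If $L\ge N_0/64$, then $\n{w_{>L}(t)}_{L^6}\le\varphi_1(t)+\varphi_2(t)$, where
\[
\n{\varphi_1}_{L^2_t}\lap1,\qquad\n{\varphi_2}_{L^{7/4}_t}\lap L^{-5/7}E^{25/42}.
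\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to divide $[0,T)$ into $\lap E^{11/6}/L$ intervals $J$ such that
\begin{equation}\label{eq:block}
\n{w_L}_{U^2_\De(J)}\lap E^{1/2}/L .
\end{equation}
Indeed, the Strichartz estimate then gives the bound $(E^{1/2}/L)^{10/3}E^{11/6}/L$, which is the claim. For $L\le E$ we use the partition $\II$.

For $L>E$, let each $J$ be a union of at most $\lceil L/E\rceil$ consecutive intervals of $\II$. This can be done with $\lap E^{11/6}/L$ intervals $J$. The product of three factors with frequencies at most $L/32$ is annihilated by $P_L$. So for $\n g_{V^2_\De(J)}\le1$,
\[
\Big|\int_J\!\int F(u)\overline{g_L}\Big|\lsm\n{g_Lu^*}_{\Ls2(J)}\n{u^*_{\gtrsim L}u^*}_{\Ls2(J)}.
\]
Apply \eqref{eq:bilX} on each $I\subset J$, and use \eqref{eq:basic} for $v^*$. This gives
\[
\n{g_Lu^*}^2_{\Ls2(J)}\lap\frac LE\cdot\frac EL+E^{-1/2}\lsm1 .
\]
For $K>L/64$, the same argument with $g=w_{K/2}+w_K+w_{2K}$ gives $\n{w_Ku^*}_{\Ls2(J)}\lap E^{1/2}/K$. By \eqref{eq:b2}, $\n{v^*_{\gtrsim L}u^*}_{\Ls2}\lap L^{-2/3}$, and $L^{-2/3}\le E^{1/2}/L$ because $L\le E^{3/2}$. Hence $\n{u^*_{\gtrsim L}u^*}_{\Ls2(J)}\lap E^{1/2}/L$, and Lemma \ref{lem:UV}(2) yields \eqref{eq:block}.

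(2) Since $P_{>L}F(w_{\le L/8})=0$, H\"older's inequality gives
\begin{equation}\label{eq:bdef}
b(t):=\n{P_{>L}F(w(t))}_{L^{6/5}}\lsm\n{w_{>L/8}(t)}_{L^{42/17}}\n{w(t)}^2_{L^{14/3}}.
\end{equation}
Interpolating $L^{42/17}$ between $L^2$ and $L^{14/3}$, we get $b\lsm(E^{1/2}/L)^{2/3}\n w_{L^{14/3}}^{7/3}$. The endpoint Strichartz estimate, \eqref{eq:L4} and Lemma \ref{lem:partition} now give
\[
\n{w_{>L}}_{\Lm26}\lap1+L^{-2/3}E^{7/12}.
\]
This implies (2) when $E^{3/4}\lsm L\le E^{11/12}$. For $L\ge E^{11/12}$, we use instead \eqref{eq:X3} on each $I\in\II$:
\[
\n{w_{>L}}_{\Lm26}\lsm(\#\II)^{1/2}E^{1/2}/L\lap E^{11/12}/L\le L^{-1/2}E^{11/24}.
\]

(3) By (2), $\n{w_{>L/8}}_{\Lm26}\lap E^{1/12}$. Interpolating with \eqref{eq:basic},
\[
\n{w_{>L/8}}_{\Lm7{42/17}}\lap(E^{1/2}/L)^{5/7}E^{1/42}.
\]
Since $\n w^2_{\Ls{14/3}}\lap E^{3/14}$, \eqref{eq:bdef} gives $\n b_{L^{7/4}_t}\lap L^{-5/7}E^{25/42}\lsm E$.

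Choose a dyadic $L'\sim E$. By (2), $P_{>L}w_{>L'}$ is $\lap1$ in $\Lm26$. Write Duhamel's formula for $P_{>L}w_{\le L'}$. The initial data and $\er$ contribute $\lap1$ in $\Lm26$, by \eqref{eq:basic} and \eqref{eq:L4}. We put all these terms into $\varphi_1$.

By the dispersive estimate and Bernstein's inequality, the contribution of $F(w)$ is bounded in $L^6$ by
\[
C\int_0^t\min\big(E^2,|t-\tau|^{-1}\big)\,b(\tau)\dd\tau .
\]
On $|t-\tau|\le E^{14}$ the kernel has $L^1$ norm $O(\log E)$, and we call this part $\varphi_2$. On $|t-\tau|>E^{14}$ the kernel has $L^{14/13}$ norm $O(E^{-1})$. By Young's inequality that part is $\lap1$ in $L^2_t$, and we add it to $\varphi_1$.
\end{proof}

\subsection{Energy bound}
We use the modified energy
\[
\HH(t)=\int\frac12|\nabla w|^2+\frac14|w|^4+\re\big(F(w)\bar v\big)\dd x .
\]
Including $v$ in the potential energy is a familiar device, see for example \cite{Cam}. Here we keep only the term that is linear in $v$.

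\begin{prop}\label{prop:energy}
Under \eqref{eq:boot}, $|\HH(T)-\HH(0)|\lap E^{467/468}$.
\end{prop}

\begin{proof}
Put $\mathcal R=2|v|^2w+v^2\bar w+F(v)$, so that $F(u)=F(w)+2|w|^2v+w^2\bar v+\mathcal R$. Using $i\partial_tw=-\De w+F(u)$ and $\partial_tv=i\De v$, we obtain
\begin{align*}
\HH'&=\re\int(i\partial_tw-\mathcal R)\,\partial_t\bar w+F(w)\,\partial_t\bar v\dd x\\
&=\im\int F(w)\De\bar v+\nabla\mathcal R\cdot\nabla\bar w+\mathcal R\,\overline{F(u)}\dd x .
\end{align*}

\textbf{Terms with no derivative on $v$.} These are $\mathcal R\overline{F(u)}$ and the part of $\nabla\mathcal R\cdot\nabla\bar w$ in which the gradient falls on $w$. They are $O\big(|v|^2(|\nabla w|^2+|w|^4+|v|^4)\big)$, so they contribute at most $CE\n v^2_{\Lm2\infty}\lap E^{1/2}$.

In all other terms we expand the differentiated factor $v$ as $\sum_Nz_N$.

\textbf{Frequencies $N>N_1$.} Integrate by parts once in $\int F(w)\De\bar z_N$. Up to conjugation, every term then has the form $\iint G_N\cdot\nabla\bar w$, with $G_N$ as in Lemma \ref{lem:dv}. By \eqref{eq:X2}, Lemmas \ref{lem:dv} and \ref{lem:partition}, and the Cauchy--Schwarz inequality in $I$,
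\[
\Big|\iint G_N\cdot\nabla\bar w\Big|\le C_\ep N^\ep E\,(\#\II)^{1/2}\alpha_N([0,T])+CE^{1/2}\beta_N([0,T]).
\]
By \eqref{eq:ab}, the sum over $N>N_1$ is $\lap E^{17/12}N_1^{-1/3}+E^{1/2}\lsm E^{35/36}$.

From now on $N_0<N\le N_1$. There are $O(\log E)$ such $N$, so it is enough to treat one of them.

\textbf{The terms from $\nabla\mathcal R$.} Here $|Q|\le v^*u^*$. By \eqref{eq:b2} and \eqref{eq:basic}, the contribution is at most
\[
CN\n{Z_Nu^*}_{\Ls2}\n{v^*}_{\Lm2\infty}\n{\nabla w}_{\Lm\infty2}\lap N^{1/3}E^{1/4}\lsm E^{25/36}.
\]

\textbf{The main term $\iint F(w)\De\bar z_N$.} Write $w=w_{\ll N}+h$ with $h=w_{>N/64}$, and expand $F(w)$. The term $F(w_{\ll N})$ is orthogonal to $z_N$. In the terms that are linear in $h$, only the frequencies $N/4\le|\xi|\le2N$ of $h$ contribute, so $h$ may be replaced there by $w_{\sim N}$. Hence the main term is $O(J_1+J_2+J_3)$, where
\[
J_1=N^2\iint Z_N|w_{\sim N}||w_{\ll N}|^2,\quad J_2=N^2\iint Z_N|h|^2|w_{\ll N}|,\quad J_3=N^2\iint Z_N|h|^3 .
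\]

\emph{Estimate of $J_1$.} The integrand equals
\[
Z_N^{2/13}\big(Z_N^2|w_{\ll N}|^2\big)^{11/26}\big(|w_{\sim N}|^{2/3}|w_{\ll N}|^{10/3}\big)^{9/26}\big(|w_{\sim N}|^{10/3}\big)^{6/26}.
\]
The four factors are controlled by \eqref{eq:R2}, \eqref{eq:b1}, Lemma \ref{lem:tm} and Lemma \ref{lem:high}(1). H\"older's inequality gives
\[
J_1\lap N^{2-2/39}\big(N^{-5/3}\big)^{11/26}\big(N^{-2/3}E^{1/2}\big)^{9/26}\big(N^{-13/3}E^{7/2}\big)^{6/26}=N^{1/78}E^{51/52}.
\]
Since $N\lsm E^{4/3}$, this is $O(E^{467/468})$.

\emph{Estimate of $J_2$.} By \eqref{eq:basic} and Lemma \ref{lem:high}(2),
\[
\n h_{\Ls{10/3}}\le\n h^{2/5}_{\Lm\infty2}\n h^{3/5}_{\Lm26}\lap N^{-7/10}E^{19/40}.
\]
H\"older's inequality, \eqref{eq:R2}, \eqref{eq:b1} and Lemma \ref{lem:partition} then give
\begin{align*}
J_2&\le N^2\n{Z_N}^{7/20}_{\Ls\infty}\n{Z_Nw_{\ll N}}^{13/20}_{\Ls2}\n{w_{\ll N}}^{7/20}_{\Ls{14/3}}\n h^2_{\Ls{10/3}}\\
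&\lap N^{2-\frac7{60}-\frac{13}{24}-\frac75}E^{\frac3{80}+\frac{19}{20}}=N^{-7/120}E^{79/80}.
\end{align*}

\emph{Estimate of $J_3$.} We use $\n h^3_{L^3}\le\n h_{L^2}^{3/2}\n h_{L^6}^{3/2}$ and Lemma \ref{lem:high}(3) with $L=N/64$:
\begin{align*}
J_3&\lsm N^2\Big(\frac{E^{1/2}}N\Big)^{3/2}\Big(\n{Z_N}_{\Lm4\infty}\n{\varphi_1}^{3/2}_{L^2_t}+\n{Z_N}_{\Lm7\infty}\n{\varphi_2}^{3/2}_{L^{7/4}_t}\Big)\\
&\lap N^{1/6}E^{3/4}+N^{-19/21}E^{23/14}.
\end{align*}
Since $E^{3/4}\le N\lsm E^{4/3}$, this is $O(E^{35/36}+E^{27/28})$.

All the contributions are $\lap E^{467/468}$, as claimed.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
The function $w(0)=\sum_{N\le N_0}z_N(0)$ does not depend on $n$. By \eqref{eq:R2}, $\n{w(0)}_{L^4}\lsm1$. By \eqref{eq:R1} and dominated convergence,
\[
\n{\nabla w(0)}^2_{L^2}\lsm\sum_{N\le N_0}N^2\n{z_N(0)}^2_{L^2}=o(N_0^{4/3})=o(E)\qquad\text{as }N_0\to\infty .
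\]
Thus \eqref{eq:boot} holds for small $T$.

Suppose that \eqref{eq:boot} holds on $[0,T]$. Then $|\int F(w)\bar v\dd x|\le E^{3/4}\n v_{L^4}\lsm E^{3/4}$. So Proposition \ref{prop:energy} gives
\[
\n{\nabla w(T)}^2_{L^2}+\n{w(T)}^4_{L^4}\le o(E)+C_\ep E^{467/468+\ep},
\]
uniformly in $n$ and $T$. Fix a small $\ep$, and then fix $N_0$ so large that the right side is at most $E/2$. By continuity, \eqref{eq:boot} holds for every $T$. Lemma \ref{lem:partition} now gives
\[
\n w_{X([0,T))}\lsm\sum_{I\in\II}\n w_{X(I)}\le C(E),
\]
with a bound independent of $n$ and $T$. \qed

\section{Optimality of the regularity}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Choose $\theta$ with $\max(s,0)<\theta<\frac13$. Let $\phi\ne0$ have a smooth Fourier transform supported in $|\xi|<\frac12$. For $m\ge3$ put $\lambda_m=2^{m!}$ and $k_m=(\lambda_m,0,0)$, and define
\[
f=\sum_{m\ge3}\lambda_m^{-\theta}e^{ik_m\cdot x}\phi\in H^s\cap L^2 .
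\]
Then
\[
e^{it\De}f^\om=\sum_m\lambda_m^{-\theta}h_m,\qquad h_m=e^{it\De}\big(e^{ik_m\cdot x}\phi^{(m)}\big),\qquad\phi^{(m)}=\sum_{|l|_\infty\le1}g_{k_m+l}\square_l\phi .
\]
The Gaussian vectors $(g_{k_m+l})_l$ are independent and identically distributed. So almost surely they are $O(m)$, and a subsequence converges to $(1,\dots,1)$. Fix such an $\om$. Along this subsequence, $\phi^{(m)}\to\phi$ in the Schwartz topology.

Suppose that $u=e^{it\De}f^\om+w$ is a solution with $w\in L^\infty([0,T];H^1)$. Constants below may depend on $u$ and $T$. Let $m$ be a large element of the subsequence, and write $\lambda=\lambda_m$ and $h=h_m$. By Galilean invariance, $h$ is bounded in $L^\infty_t(L^2_x\cap L^\infty_x)$, and on $[0,T]\times\R^3$,
\[
|h|\lsm\jb{x_1-2\lambda t}^{-1},\qquad\n h_{\Ls4}\sim1 .
\]
Decompose
\[
u=y+\lambda^{-\theta}h+r,\qquad y=w+\sum_{m'<m}\lambda_{m'}^{-\theta}h_{m'} .
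\]
In $L^\infty_t(L^2_x\cap L^6_x)$, the functions $u$ and $y$ are $O(1)$ and $r$ is $O(\lambda^{-1})$. Also $\n{\nabla y}_{\Lm\infty2}\lsm\lambda_{m-1}=\lambda^{1/m}$.

The function $y$ solves $i\partial_ty+\De y=F(u)$, and $F(u)\in\Lm\infty2$. The local mass identity gives
\[
\frac{\mathrm d}{\mathrm dt}\int\arctan(2\lambda t-x_1)|y|^2\dd x=2\lambda\int\frac{|y|^2}{\jb{x_1-2\lambda t}^2}\dd x+O(\lambda^{1/m}).
\]
Integrating in time, we obtain $\n{yh}^2_{\Ls2}\lsm\lambda^{-1+1/m}$.

Since $h$ is a free wave at frequency $\lambda$, Duhamel's formula gives
\begin{equation}\label{eq:test}
\int_0^T\!\!\int F(u)\bar h\dd x\dd t=i\int w(T)\overline{h(T)}\dd x=O(\lambda^{-1}).
\end{equation}
On the other hand, expanding $F(u)$,
\[
\int_0^T\!\!\int F(u)\bar h=\lambda^{-3\theta}\n h^4_{\Ls4}+\int_0^T\!\!\int F(y)\bar h+O\big(\lambda^{-\theta}\n{yh}^2_{\Ls2}+\lambda^{-2\theta}\n{yh}_{\Ls2}+\lambda^{-1}\big).
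\]
The second term is $O\big(\lambda^{-1}\n{\nabla F(y)}_{\Lm\infty{6/5}}\big)=O(\lambda^{-1+1/m})$. Because $\theta<\frac13$, every term after the first is $o(\lambda^{-3\theta})$ as $m\to\infty$. So the left side of \eqref{eq:test} has size $\lambda^{-3\theta}$, which is much larger than $\lambda^{-1}$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BOP} \'A. B\'enyi, T. Oh and O. Pocovnicu, \emph{On the probabilistic Cauchy theory of the cubic nonlinear Schr\"odinger equation on $\R^d$, $d\ge3$}, Trans. Amer. Math. Soc. Ser. B 2 (2015), 1--50.

\bibitem{Bou94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994), 1--26.

\bibitem{Bou98} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998), 253--283.

\bibitem{BT} N. Burq and N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I: local theory}, Invent. Math. 173 (2008), 449--475.

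\bibitem{Caf} L. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000), 547--563.

\bibitem{CL} L. Caffarelli and Y. Y. Li, \emph{A Liouville theorem for solutions of the Monge--Amp\`ere equation with periodic data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 97--120.

\bibitem{Cam} N. Camps, \emph{Scattering for the cubic Schr\"odinger equation in 3D with randomized radial initial data}, arXiv:2110.10752.

\bibitem{CFU} J.-B. Casteras, J. F\"oldes and G. Uraltsev, \emph{Higher order expansion for the probabilistic local well-posedness theory for a cubic nonlinear Schr\"odinger equation}, arXiv:2401.08872.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

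\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004), 987--1014.

\bibitem{CO} J. Colliander and T. Oh, \emph{Almost sure well-posedness of the cubic nonlinear Schr\"odinger equation below $L^2(\T)$}, Duke Math. J. 161 (2012), 367--414.

\bibitem{Dod} B. Dodson, \emph{Global well-posedness and scattering for nonlinear Schr\"odinger equations with algebraic nonlinearity when $d=2,3$ and $u_0$ is radial}, Camb. J. Math. 7 (2019), 283--318.

\bibitem{DLM} B. Dodson, J. L\"uhrmann and D. Mendelson, \emph{Almost sure local well-posedness and scattering for the 4D cubic nonlinear Schr\"odinger equation}, Adv. Math. 347 (2019), 619--676.

\bibitem{Fos} D. Foschi, \emph{Inhomogeneous Strichartz estimates}, J. Hyperbolic Differ. Equ. 2 (2005), 1--24.

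\bibitem{GV} J. Ginibre and G. Velo, \emph{Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations}, J. Math. Pures Appl. 64 (1985), 363--401.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941; erratum, 27 (2010), 971--972.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem{KM} C. Kenig and F. Merle, \emph{Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions}, Trans. Amer. Math. Soc. 362 (2010), 1937--1962.

\bibitem{KMV} R. Killip, J. Murphy and M. Visan, \emph{Almost sure scattering for the energy-critical NLS with radial data below $H^1(\R^4)$}, Comm. Partial Differential Equations 44 (2019), 51--71.

\bibitem{KTV} H. Koch, D. Tataru and M. Visan, \emph{Dispersive equations and nonlinear waves}, Oberwolfach Seminars 45, Birkh\"auser, 2014.

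\bibitem{Kol} A. Kolesnikov, \emph{On Sobolev regularity of mass transport and transportation inequalities}, Theory Probab. Appl. 57 (2013), 243--264.

\bibitem{Li} Y. Y. Li, \emph{Some existence results for fully nonlinear elliptic equations of Monge--Amp\`ere type}, Comm. Pure Appl. Math. 43 (1990), 233--271.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

\bibitem{Ser} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{SSW} J. Shen, A. Soffer and Y. Wu, \emph{Almost sure well-posedness and scattering of the 3D cubic nonlinear Schr\"odinger equation}, arXiv:2110.11648.

\bibitem{SSW2} J. Shen, A. Soffer and Y. Wu, \emph{Almost sure scattering for the nonradial energy-critical NLS with arbitrary regularity in 3D and 4D cases}, arXiv:2111.11935.

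\bibitem{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$}, arXiv:2609.24830.

\end{thebibliography}

\end{document}
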